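# Whitehead spaces, birth-death points and higher torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rings over which the simplicial and the differential model of Igusa's Whitehead space agree, and we show that stabilisation creates no new homology. The geometric counterpart is that every family with connected fibres and a section acquires a fibre-wise Morse function after multiplication by a sphere and a base change of non-zero degree. We deduce the comparison formula for the Bismut–Lott torsion form for all families of closed manifolds and all flat vector bundles. In particular, Goette's conjecture on analytic torsion and Igusa–Klein torsion holds.

---

Let $p\colon M\to B$ be a smooth bundle of closed manifolds with vertical tangent bundle $TX$. Let $F\to M$ be a flat complex vector bundle with fibre-wise cohomology $H\to B$. We call $h\colon M\to\mathbb R$ a *generalised Morse function* if its fibre-wise critical points are non-degenerate or of birth-death type and its vertical differential is transversal to the zero section. Such functions always exist, even framed ones ([I1], [EM]). Homotopies are always taken through functions with these two kinds of singularities.

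The Thom–Smale complexes of $h$ are classified by a map to Igusa's Whitehead space $Wh(R,G)$, where $R\ne0$ is a ring and $G\subset R^\times$ ([I2]). Births and deaths correspond to elementary expansions. Without expansions, one obtains the pre-Whitehead space $Wh'(R,G)$. In Chapter 6 of [G2], Goette constructs forgetful maps
$$Wh^{\rm simp}(R,G)\xleftarrow{\ \Phi_1\ }Wh^{\rm mix}(R,G)\xrightarrow{\ \Phi_2\ }Wh^{\rm diff}(R,G)$$
between three models, and proves that they are homotopy equivalences for real matrix algebras. This is how he connects analytic and topological torsion for families with a fibre-wise Morse function. We treat both the restriction on the ring and the restriction on the family.

**0.1. Theorem.** *Let $R$ be any ring, and define the mixed and differential models using polynomial forms with coefficients in $R$. Then $\Phi_1$ is a homotopy equivalence, and $\Phi_2$ is a homotopy equivalence if and only if $R$ is a $\mathbb Q$-algebra. If $R$ is an $\mathbb R$-algebra, both maps are also equivalences for smooth forms.*

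Let $\varepsilon_j$ be the operator on $H_*(Wh'(R,G);\mathbb Z)$ given by elementary expansion in degree $j$. Let $\prod'$ denote the weak product.

**0.2. Theorem.** *In each of the three models,*
$$H_*\bigl(Wh'(R,G)\bigr)\bigl[\varepsilon_j^{-1}:j\in\mathbb Z\bigr]\cong H_*\Bigl(Wh(R,G)\times{\prod_{j\ne0}}'\,Q(BG_+)\Bigr),$$
*and $H_*(Wh'(R,G);\mathbb Z)\to H_*(Wh(R,G);\mathbb Z)$ is surjective.*

For a $\mathbb Q$-algebra, a real cohomology class on Igusa's space is therefore determined by its values on differential superconnections of constant rank. The same phenomenon occurs for functions. Let $\theta$ denote the height function on a sphere.

**0.3. Theorem.** *Let $B$ be closed, connected and oriented of dimension $n\ge1$, and let the fibres of $p$ be connected. Let $h$ be a generalised Morse function, and let $N\ge n$. The following are equivalent.*

1. *The map $p_*\colon H_n(M;\mathbb Q)\to H_n(B;\mathbb Q)$ is non-zero.*
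2. *There is a map $\kappa\colon B'\to B$ of non-zero degree from a closed oriented $n$-manifold, such that $\kappa^*h+\theta$ on $\kappa^*M\times S^N$ is homotopic to a fibre-wise Morse function.*

We use the notation and normalisation of [G1]. Thus $\mathcal T$ is the analytic torsion form of [BL], $\mathrm{ch}^{\rm o}$ is the Kamber–Tondeur form, $\psi$ is the Mathai–Quillen current, and ${}^0\!J$ is the additive genus of [BG]. The torsion form $T(A',g^V,h^V)$ of the Thom–Smale complex is recalled in 3.a. The critical set $C$ of $h$ is a closed manifold, oriented so that $p|_C$ has local degree $(-1)^{\rm ind}$. The positive and negative eigenspaces of the Hessian define stable bundles $T^sX$ and $T^uX$ on $C$.

**0.4. Theorem.** *Let $B$ be closed and oriented of even dimension $n>0$. Let $F$ be any flat bundle and $h$ any generalised Morse function. Choose $g^F$ parallel along the fibres near the birth-death points. Then*
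$$\begin{aligned}\int_B\Bigl(\mathcal T(T^HM,g^{TX},\nabla^F,g^F)-T(A',g^V,h^V)-\widetilde{\mathrm{ch}}{}^{\rm o}(H,g^H_{L^2},g^H_V)\Bigr)\qquad\\=-\int_B\int_{M/B}\mathrm{ch}^{\rm o}(F,g^F)\,(\nabla^{TX}h)^*\psi+\operatorname{rk}F\int_C{}^0\!J(T^sX-T^uX).\end{aligned}$$

Such metrics $g^F$ always exist. Over an arbitrary base, the theorem applies to every cycle, so it determines $\mathcal T$ modulo exact forms in positive degrees. Degree $0$ is the theorem of Bismut and Zhang [BZ].

**0.5. Corollary.** *If $F$ and $H$ carry parallel metrics, then for every family of closed manifolds, the analytic torsion class and the Igusa–Klein torsion satisfy*
$$\mathcal T(M/B;F)=\tau(M/B;F)^{[\ge2]}+\operatorname{rk}F\int_{M/B}e(TX)\,{}^0\!J(TX)\quad\in H^*(B;\mathbb R).$$

For fibre-wise Morse functions, the last two statements are Theorems 0.1 and 0.3 of [G1]. The second is proved in [G2], and both build on [BG]. Corollary 0.5 is conjectured in [G1] and announced in [G3].

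Puchol, Zhang and Zhu [PZZ2] proved the comparison for the trivial line bundle, with partial results for finite holonomy. Fu and Zhang [FZ] treated finite holonomy in $GL_r(\mathbb Q)$. Puchol and Yan [PY] allow birth-death points. They assume that $F$ is unitary and that Smale's transversality condition holds fibre-wise, and they subtract the torsion of a trivial bundle. Theorem 0.4 needs none of these conditions.

No new analysis is involved. We quote Theorem 0.1 of [G1], the gluing formula of [PZZ1] (reproved in [Y]), and Igusa's construction of the Thom–Smale complex, in the forms stated in Section 3. We make no claim about Dwyer–Weiss–Williams torsion.

Section 1 proves Theorems 0.1 and 0.2. Section 2 proves Theorem 0.3. In Section 3, we reduce Theorem 0.4 to families with a section, and from there to Morse functions.

## 1. The Whitehead space over an arbitrary ring

Over $\mathbb R$, the models can also be compared by iterated integrals, see [I4]. We use instead the lifting argument for nilpotent Maurer–Cartan equations familiar from deformation theory, cf. [Ge].

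### 1.a. Whitehead categories

Let $\mathcal A$ be a simplicial differential graded ring containing $R$ as constants. For a finite graded poset $P$, let $T_P$ be the ring of integer matrices spanned by the $e_{\alpha\beta}$ with $\beta\prec\alpha$. We give $e_{\alpha\beta}$ the degree $\operatorname{ind}\alpha-\operatorname{ind}\beta$, and put
$$MC_P(\mathcal A)_k=\{\,a\in(\mathcal A_k\otimes T_P)^1\mid da+a^2=0\,\}.$$

The category $\mathcal W'_k(\mathcal A)$ has objects $(P,a)$ with $a\in MC_P(\mathcal A)_k$. A morphism $(P,a)\to(Q,b)$ consists of a graded bijection $f$ whose inverse preserves the order, and a map $g\colon P\to G$, such that $b_{f\alpha,f\beta}=g_\alpha a_{\alpha\beta}g_\beta^{-1}$.

The elementary object of degree $j$ has two related generators of degrees $j$ and $j+1$ with constant incidence $1$. Let $\mathcal S$ be the groupoid of direct sums of elementary objects. The stabilised category $\mathcal W_k(\mathcal A)$ has the same objects as $\mathcal W'_k(\mathcal A)$. Its morphisms $x\to y$ are pairs $(e,\ x\oplus e\to y)$ with $e\in\mathcal S$, up to isomorphism of $e$. These are the compositions of morphisms and expansions, with the evident relations. The realisations of $\mathcal W'$ and $\mathcal W$ are $Wh'$ and $Wh$.

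For the simplicial model, $\mathcal A_k$ is the ring of normalised $R$-valued cochains on $\Delta^k$. For the differential model, it is
$$\Omega(\Delta^k)=\mathbb Z[t_0,\dots,t_k,dt_0,\dots,dt_k]\big/\bigl(\textstyle\sum t_i-1,\sum dt_i\bigr)\otimes R,$$
or, for an $\mathbb R$-algebra, the ring of smooth forms tensored over $\mathbb R$ with $R$.

For the mixed model, let $X_i\subset\Delta^k$ be the face spanned by $i,\dots,k$. An element $a'\in\mathrm{Mix}_k$ consists of a form $a'(\emptyset)\in\Omega(\Delta^k)$ and, for each $I=(i_0<\dots<i_{l-1})$ with $l\geq1$, a form $a'(I)\in\Omega(X_{i_{l-1}})$ that restricts to zero at the vertex $i_{l-1}$. The degree of $a'(I)$ is $l$ plus its form degree. Let $a(I,i)$ be the restriction of $a'(I)$ to the vertex $i$, and set $a(\emptyset)=0$. Goette's formulae are
$$\begin{aligned}(Da')(I)&=\sum_j(-1)^ja'(I\setminus i_j)+(-1)^l\bigl(a(I)+da'(I)\bigr),\\ (a'b')(I)&=\sum_ja(i_0,\dots,i_j)\,b'(i_j,\dots,i_{l-1})+a'(I)\,b'(\emptyset).\end{aligned}$$
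They have integer coefficients and define a simplicial differential graded ring for every $R$. The forgetful maps are $\Phi_1a'=a$ and $\Phi_2a'=a'(\emptyset)$.

### 1.b. Comparison of the models

**1.1. Lemma.** *Let $\mathcal A\to\mathcal B$ be a map such that each*
$$\pi_k\colon\mathcal A_k\to\mathcal A(\partial\Delta^k)\times_{\mathcal B(\partial\Delta^k)}\mathcal B_k$$
*is surjective with acyclic kernel. Then it induces homotopy equivalences on $Wh'$ and on $Wh$.*

*Proof.* Let $K=\ker\pi_k$, and let $a\in(\mathcal A_k\otimes T_P)^1$ lift a Maurer–Cartan element of the target. Suppose that $c=da+a^2$ lies in $K\otimes T_P^r$, where $T_P^r$ is the $r$-th power of $T_P$. Then $dc=ca-ac$ lies in $K\otimes T_P^{r+1}$. By acyclicity, $c\equiv db$ modulo $K\otimes T_P^{r+1}$ for some $b\in K\otimes T_P^r$. Replacing $a$ by $a-b$ increases $r$. As $T_P$ is nilpotent, we arrive at a Maurer–Cartan lift. Thus $MC_P(\mathcal A)\to MC_P(\mathcal B)$ is a trivial Kan fibration.

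A chain of $q$ morphisms in $\mathcal W_k$ or $\mathcal W'_k$ is given by the matrix $a$ of its first object and by discrete data: posets, bijections, elementary pairs and elements of $G$. These data depend neither on $k$ nor on the model. The only further condition on $a$ is triangularity for the order pulled back from the last poset. So in degree $q$, the map of nerves is a disjoint union of maps $MC_P(\mathcal A)\to MC_P(\mathcal B)$. The realisation lemma for bisimplicial sets finishes the proof. ∎

*Proof of Theorem 0.1.* The simplicial ring of integral polynomial functions has an edge from $0$ to $1$, so all simplicial modules over it are contractible. Hence compatible forms on a union of faces extend over the simplex, for every $R$.

We check the hypothesis of Lemma 1.1. For $k=0$, all three rings equal $R$. Let $k\ge1$, and let $\Lambda_i\subset X_i$ be the union of the proper faces containing the vertex $i$. An element of $\mathrm{Mix}(\partial\Delta^k)$ determines $a'(I)$ unless $I=(0,\dots,l-1)$. It prescribes $a'(\emptyset)$ on $\partial\Delta^k$, and it prescribes $a'(0,\dots,l-1)$ on $\Lambda_{l-1}$ for $1\le l\le k$. Moreover $a'(0,\dots,k)=0$.

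All these forms extend. In doing so, we may prescribe either the extension $a'(\emptyset)$ or the value $a(0,\dots,k)$ of $a'(0,\dots,k-1)$ at the vertex $k$. So $\pi_k$ is surjective for both $\Phi_1$ and $\Phi_2$.

The kernel of $\mathrm{Mix}_k\to\mathrm{Mix}(\partial\Delta^k)$ is the total complex of
$$\Omega(X_0,\partial X_0)\hookrightarrow\Omega(X_0,\Lambda_0)\to\Omega(X_1,\Lambda_1)\to\dots\to\Omega(X_{k-1},\Lambda_{k-1}).\tag{1.2}$$
The restriction $\Omega(X_{i-1},\Lambda_{i-1})\to\Omega(X_i,\Lambda_i)$ has kernel $\Omega(X_{i-1},\partial X_{i-1})$ and image $\Omega(X_i,\partial X_i)$.

For $\Phi_1$, we obtain $\ker\pi_k$ by replacing the last term of (1.2) by $\Omega(X_{k-1},\partial X_{k-1})$. The sequence then becomes exact, so $\ker\pi_k$ is acyclic. For $\Phi_2$, we obtain $\ker\pi_k$ by deleting the first term. If $\mathbb Q\subset R$, each remaining term $\Omega(X_i,\Lambda_i)$ is acyclic, by radial integration from the vertex $i$. This proves all the positive assertions.

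Now assume that $\Phi_2$ is an equivalence for polynomial forms. We show that $R\to R_{\mathbb Q}=R\otimes\mathbb Q$ is bijective. Take as base point $(P,0)$, where $P=\{\beta\prec\alpha\}$ lies in degree $0$. The cohomology of the complexes $R^P$ forms a local system on $Wh^{\rm simp}$ ([G2]). It is natural in $R$, and its fibre at the base point is $R^2$. A polynomial $u(t)$ with $u(0)=0$ defines a loop in $Wh^{\rm mix}$ by
$$a'(\emptyset)=du\,e_{\alpha\beta},\qquad a'(0)=u\,e_{\alpha\beta}.$$
For the appropriate orientation, its monodromy is $1+u(1)e_{\alpha\beta}$.

Suppose that $mr=0$ with $r\in R$ and $m\ge1$. The form $s^mr\,dt$ on the square is closed, and it is a null-homotopy of the loop $r\,dt$ in $Wh^{\rm diff}$. Hence the loop given by $u=rt$ is trivial, and its monodromy gives $r=0$.

Next, let $r\in R$ and $m\geq1$. The loop $rt^{m-1}dt$ lifts to $Wh^{\rm mix}$ up to homotopy. Over $R_{\mathbb Q}$, where $\Phi_2$ is an equivalence, this lift is homotopic to the loop given by $u=rt^m/m$. So $1+\frac rm e_{\alpha\beta}$ comes from a matrix over $R$, and $r/m$ lies in the image of $R$. ∎

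### 1.c. Undoing stabilisation

We use Quillen's construction $\mathcal S^{-1}\mathcal X$ from [Gr]. Let a symmetric monoidal groupoid $\mathcal S$ with faithful translations act on a category $\mathcal X$. Then
$$H_*(\mathcal S^{-1}\mathcal X)=(\pi_0\mathcal S)^{-1}H_*(\mathcal X).$$
If all morphisms of $\mathcal X$ are monic and all functors $e\mapsto x\oplus e$ are faithful, then $\mathcal S^{-1}\mathcal S\to\mathcal S^{-1}\mathcal X\to\langle\mathcal S,\mathcal X\rangle$ is a homotopy fibre sequence over each base point.

*Proof of Theorem 0.2.* These hypotheses hold for $\mathcal X=\mathcal W'_k$, and $\langle\mathcal S,\mathcal W_k'\rangle=\mathcal W_k$ by definition. Let $\mathcal F$ be the groupoid of finite sets and $G$-monomial isomorphisms. Its group completion is $Q(BG_+)$ by the Barratt–Priddy–Quillen–Segal theorem, and $\mathcal S\simeq\prod'_j\mathcal F$.

Forget the order, the matrix and the generators of degree $0$. This gives a monoidal functor $\mathcal W_k'\to\mathcal G=\prod'_{j\ne0}\mathcal F$. On homotopy groups, the composition $\mathcal S^{-1}\mathcal S\to\mathcal S^{-1}\mathcal W'_k\to\mathcal G^{-1}\mathcal G$ is, up to translation,
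$$(x_j)_{j\in\mathbb Z}\longmapsto(x_{j-1}+x_j)_{j\ne0}.$$
This is bijective on finitely supported sequences. Therefore $\mathcal S^{-1}\mathcal W'_k\to\mathcal W_k\times\mathcal G^{-1}\mathcal G$ is a homotopy equivalence.

All maps are natural in $k$, and localisation is exact, so the isomorphism follows on realisations. In particular, the localised homology of $Wh'$ maps onto $H_*(Wh)$. Each $\varepsilon_j$ acts as the identity on $H_*(Wh)$, so $H_*(Wh')$ already maps onto it. ∎

## 2. Elimination of birth-death points

A cancelling pair of critical points need not die if we can carry it along until it is to be born again. We first produce a route for the pair by a base change, and then insert the pair along that route. In this section, $B$ is closed, connected and oriented of dimension $n\ge1$.

### 2.a. Completing an immersion to a covering

The following construction is modelled on the completion of an immersion of graphs to a covering, cf. [St].

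**2.1. Lemma.** *Let $E\to B$ be a fibre bundle with path-connected fibres and a section. Let $\pi\colon D\to B$ be an immersion of a compact $n$-manifold with boundary, and let $s\colon D\to E$ be continuous over $B$. Then there are a smooth map $\kappa\colon B'\to B$ of non-zero degree, a finite set $L$, and an embedding $\kappa^*D\subset B'\times L$ over $B'$, such that $\kappa^*s$ extends to a map $B'\times L\to\kappa^*E$ over $B'$.*

*Here $B'$ is a closed connected oriented $n$-manifold, and $\kappa$ can be chosen transversal to $\pi|_{\partial D}$ and to finitely many other given maps.*

*Proof.* Attach an open collar to $D$, obtaining $\hat D$, and extend $\pi$ and $s$. Let $D_1\subset\hat D$ be a compact neighbourhood of $D$. Cover $D_1$ by finitely many open sets on which $\pi$ is injective. Triangulate $B$ so finely that for each $c\in D_1$, every closed simplex containing $\pi(c)$ lifts through $c$ into one of these sets.

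For an $n$-simplex $\sigma$, let $L_\sigma$ be the finite set of lifts $l\colon\sigma\to\hat D$ that meet $D_1$. Put $L=\coprod_\sigma L_\sigma$. Since the fibres are connected, $s\circ l$ is homotopic over $\sigma$ to the given section. It therefore extends to a section $s_l$ over all of $B$.

Let $\sigma$ and $\sigma'$ meet in an $(n-1)$-simplex $\tau$. Let $w_\tau$ be the involution of $L$ that exchanges $l\in L_\sigma$ and $l'\in L_{\sigma'}$ whenever $l|_\tau=l'|_\tau$, and fixes all other elements. It is well defined because a lift is determined by one value. By construction,
$$s_{w_\tau l}|_\tau=s_l|_\tau\qquad\text{for all }l\in L.\tag{2.2}$$
Set
$$Z=\coprod_\sigma\sigma\times\operatorname{Sym}(L)\Big/\sim,\qquad(b,\sigma,\omega)\sim(b,\sigma',w_\tau\omega)\quad\text{for }b\in\tau.$$
Each $(n-1)$-face of $Z$ bounds exactly two $n$-simplices, with opposite orientations. Thus $Z$ is a cycle, and the projection $Z\to B$ maps it to $|L|!\,[B]$. By (2.2), the formula
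$$S\bigl([b,\sigma,\omega],m\bigr)=s_{\omega(m)}(b)$$
defines a continuous map $S\colon Z\times L\to E$ over $B$.

Given $z=[b,\sigma,\omega]$ and $c\in D_1$ over $b$, let $l\in L_\sigma$ be the lift through $c$, and put $m(z,c)=\omega^{-1}(l)$. If $b\in\tau$, then $w_\tau$ exchanges the lifts of $\sigma$ and $\sigma'$ through $c$, so $m$ is well defined. It is locally constant over each of the finitely many closed simplices of $Z$, hence locally constant on $Z\times_BD_1$. For fixed $z$ it is injective in $c$, and $S(z,m(z,c))=s(c)$. This proves the assertion for $D_1$, with $Z$ in place of $B'$.

By Thom's theorem, some closed oriented $n$-manifold $B'$ maps to $Z$ so that the composition $\kappa_0\colon B'\to B$ has non-zero degree. Passing to a component, we may take $B'$ connected. Approximate $\kappa_0$ by a smooth transversal map $\kappa$. Lifting the short paths from $\kappa$ to $\kappa_0$ along $\pi$ gives an injection $\kappa^*D\to\kappa_0^*D_1\subset B'\times L$ over $B'$. It is an embedding of a compact submanifold of codimension $0$. The covering homotopy extension property now deforms $S$ into an extension of $\kappa^*s$. ∎

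### 2.b. Continuing a cancelling pair

A birth-death point has *index* $i$ if its Hessian has $i$ negative eigenvalues. By transversality, these points form an $(n-1)$-manifold $\Sigma$ immersed in $B$. On one side of $\Sigma$ there are two nearby critical points, of indices $i$ and $i+1$. We call the other side *empty*. The local modification in the next proof is the usual creation of a cancelling pair.

**2.3. Lemma.** *Let $E\to B$ be a smooth bundle with fibres of dimension $m>n+i$. Let $h$ be a generalised Morse function on $E$ with compact critical set, and let $\Sigma$ be its set of birth-death points of index $i$. Let $\Theta$ be a compact $n$-manifold with boundary $\Sigma$, with an immersion $\Theta\to B$ that extends the projection of $\Sigma$ to the empty side.*

*Assume that $\Sigma\subset E$ extends to a map $\Theta\to E$ over $B$, and that the negative eigenspace bundle extends from $\Sigma$ to $\Theta$. Then a compactly supported homotopy of $h$ removes $\Sigma$ and leaves the other birth-death points unchanged. The final function has no new birth-death points.*

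*Proof.* We first find a normal form for $h$ along $\Theta$.

Extend $\Sigma$ to an open $n$-dimensional submanifold $\Gamma\subset E$ transversal to the fibres. The Morse lemma with parameters gives fibre-wise coordinates $(z,w)\in\mathbb R\oplus W$ around $\Gamma$, with $W=W^-\oplus W^+$ a Euclidean bundle, such that
$$h=k(x,z)+Q(w),\qquad Q(w)=|w^+|^2-|w^-|^2,\qquad x\in\Gamma.\tag{2.4}$$
After orienting and translating $z$, and moving $\Gamma$ to the new zero section, we have
$$\partial_z^3k>0,\qquad\partial_z^2k(x,0)=0.\tag{2.5}$$
The function $t(x)=\partial_zk(x,0)$ cuts out $\Sigma$ transversally, and the empty side is $\{t>0\}$. So we may identify a collar of $\Theta$ with $\{t\ge0\}\subset\Gamma$.

Deform $\Theta\to E$ over $B$ so that it is smooth and equals the inclusion near $\Sigma$. Pairs of distinct points of $\Theta$ over the same base point form an $n$-dimensional set. So do pairs consisting of a point of $\Theta$ and a critical point in the same fibre. Coincidence in $E$ has codimension $m>n$. By general position relative to a collar, we may thus assume that $\Theta$ is embedded and meets the critical set only in $\Sigma$.

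The vertical kernel of $dh$ extends $W$ over $\Theta$. By assumption, $W^-$ extends as an abstract bundle. Its embedding into $W$ extends too, because the Stiefel manifold $V_i(\mathbb R^{m-1})$ is $(n-1)$-connected. Extend $W^+$ as a complement, and extend the coordinates $(z,w)$ along $\Theta$, with $\partial_zh>0$ on $\Theta\setminus\Sigma$.

By a partition of unity, extend $k$ so that (2.5) holds, $k(x,0)=h(x)$, and $t>0$ on $\Theta\setminus\Sigma$. Over $\Theta\setminus\Sigma$, replace $z$ by the solution $z'$ of $k(x,z')=h-Q(w)$. This changes nothing near $\Sigma$. Now (2.4) and (2.5) hold on an embedded tube $|z|,|w|\le\rho$ over $\Theta\cup\{-\delta_0<t\le0\}$.

Choose cut-off functions as follows.

- Let $\beta$ equal $1$ near $0$ and have support in $[0,\rho^2)$.
- Let $\eta$ be odd with support in $[-2,2]$, such that $\eta'=1$ near $0$, $\eta'$ is non-increasing on $[0,1]$, and $\eta'\le0$ on $[1,\infty)$.
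- For $0<\delta<\min(1,\delta_0)$, let $\mu(t)\ge0$ be smooth with $\mu(t)>t$. We require $\mu=0$ for $t\le-\delta$, $\mu\le\delta$ for $t\le0$, and $\mu\le t+1$ for $t\ge0$.

For $u\in[0,1]$, set
$$h_u=h-u\,\mu(t)\,\beta(|w|^2)\,\epsilon\,\eta(z/\epsilon).$$
Fix $\epsilon<\rho/2$ so small that $\epsilon\,(1+\max t)\sup|\beta'|\sup|\eta|<1$. Since $|\nabla Q|=2|w|$, all critical points of $h_u$ in the tube lie on $w=0$, and they are non-degenerate in the $w$-directions. They are the zeros of
$$\ell(z)=\partial_zk(x,z)-u\,\mu(t)\,\eta'(z/\epsilon).$$

Next fix $\delta$ with $\delta\epsilon^{-2}\sup|\eta'''|<\inf\partial_z^3k$. If $t\le0$, then $\ell''>0$ and $\ell'(0)=0$. If $t\ge0$, then $z\ell'(z)>0$ for $0<|z|\le\epsilon$, and $\ell>0$ for $|z|\ge\epsilon$.

In both cases, the only possible multiple zero of $\ell$ is $z=0$. There $\ell''(0)>0$, so every degenerate critical point of $h_u$ is of birth-death type. For $u=1$, we have $\ell(0)=t-\mu(t)<0$. Thus $h_1$ has no degenerate critical point in the tube. ∎

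### 2.c. Existence of Morse functions

*Proof of Theorem 0.3.* The critical set of a fibre-wise Morse function is a non-empty finite covering of $B'$, and it maps to $M$ over $B$. So (2) implies (1).

Assume (1). By Thom's theorem, a closed oriented $n$-manifold maps to $M$ with non-zero degree over $B$. After pulling back along a transversal approximation, we may assume that $p$ has a section. Let $d$ be the dimension of the fibres, and let $E$ be the product of $M$ with the open southern hemisphere. On $E$, the function $h+\theta$ has compact critical set. Its birth-death points have indices $i\le d-1$, so $d+N>n+i$.

Let $i$ be the least index of a birth-death point in $E$, and let $\Sigma$ be the set of those of index $i$. Let $D$ be the closure of the set of non-degenerate critical points of index $i$. By minimality of $i$, the boundary of $D$ is exactly $\Sigma$. Near $\Sigma$, we identify $D$ with $\{t\le0\}\subset\Gamma$ as in (2.4). This makes $D\to B$ an immersion.

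Apply Lemma 2.1 to the map $D\to E\times BO(i)$ given by the inclusion and the negative eigenspace bundle. Choose $\kappa$ transversal to all birth-death sets. Then
$$\Theta=(B'\times L)\setminus\operatorname{int}\kappa^*D$$
has boundary $\kappa^*\Sigma$ and lies on the empty side. It satisfies the hypotheses of Lemma 2.3, which removes the birth-death points of index $i$.

After at most $d$ such steps, the function is fibre-wise Morse on the pull-back of $E$. The same argument applies to $-(h+\theta)$ on the northern hemisphere. ∎

## 3. The comparison formula

From now on, $B$ is closed, connected and oriented of even dimension $n>0$.

### 3.a. The torsion form of a generalised Morse function

A *split Morse–Bott function* on a family $E\to B$ is a function $\varphi$ whose fibre-wise critical set consists of subbundles $M_j$ at distinct constant levels. Near $M_j$, we require coordinates $M_j\times\mathbb R^{q_j}$ in which $\varphi$ is a constant plus a fixed non-degenerate quadratic form of index $i_j$.

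Given generalised Morse functions $h_j$ on $M_j$, let $e$ be supported near $\bigcup M_j$ and equal to the pull-back of $h_j$ near $M_j$. For small $\epsilon>0$, the function $\varphi^\natural=\varphi+\epsilon e$ is a generalised Morse function. Its critical set is the union of those of the $h_j$. Near $M_j$, we always take $g^F$ to be pulled back from $M_j$.

We recall Igusa's construction ([I2], Chapter 4; [I3], Section 2), followed by Goette's passage to the differential model. Over each simplex of a fine triangulation of $B$, it gives a graded flat bundle $V=\bigoplus F\otimes o(T^uX)$. The sum runs over the sheets of $C$, omitting certain pairs near the birth-death set. It also gives a flat superconnection $A'$ of total degree $1$ with cohomology $H$, such that $A'-\nabla^V$ strictly increases $h$.

On common faces, these data agree up to elementary expansions by the omitted pairs, whose differential is parallel transport up to sign. As in [G2], the twist by $o(T^uX)$ replaces a choice of orientations. We quote three properties.

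**(T1)** The construction is natural under pull-back. Given a homotopy of $h$, complexes over $B\times\{0,1\}$ extend over $B\times[0,1]$. We call two complexes *concordant* if they are joined by such a complex on the constant critical set.

**(T2)** For a fibre-wise Morse function, the complex is concordant to that of [G1]. This is the comparison with Igusa's functor in Chapter 6 of [G2].

**(T3)** The complex of $\varphi^\natural$ is filtered by the levels of $\varphi$. Its subquotients are concordant to the complexes of the $h_j$, shifted by $i_j$. This is the geometric content of Igusa's suspension theorem and local equivalence lemma ([I3], Section 3), and it involves no assumption on the cohomology.

Let $g^V$ be induced by $g^F$. Let $N^V$ and $h^V$ act on $V$ by the degree and by the critical value. Consider the metrics
$$g_t=t^{N^V}e^{-2c(t)h^V}g^V,$$
where $c(t)=1/t$ for small $t$ and $c(t)=0$ for large $t$. In positive degrees and modulo exact forms, the torsion form of [G1], Section 2, is
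$$T(A',g^V,h^V)=-\int_0^\infty\iota_{\partial_t}\mathrm{ch}^{\rm o}(A',g_t)\,dt .$$
It satisfies
$$dT=\mathrm{ch}^{\rm o}(V,g^V)-\mathrm{ch}^{\rm o}(H,g^H_V).\tag{3.1}$$
The integral converges at $0$ by triangularity, and at $\infty$ by the spectral gap of the finite-dimensional Laplacian. Both estimates are uniform in compact families on which $H$ has constant rank.

By our choice of $g^F$, an elementary summand is isometric to $F\otimes(\mathbb C\xrightarrow{\,1\,}\mathbb C)$ with some metrics on the two lines. By the product rule, its form $\mathrm{ch}^{\rm o}$ is $\operatorname{rk}F$ times that of the second factor. The latter is an odd form pulled back from the two-dimensional space of metrics, so it has degree $1$. Elementary summands therefore do not contribute to $T$ in positive degrees. Hence $T$ is a well-defined piece-wise smooth form on $B$.

### 3.b. Splitting the formula into three terms

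The following device absorbs the torsion forms of exact sequences. A similar one for filtered unitary bundles is used in [PZZ2].

**3.2. Lemma.** *There is a real-valued function $\nu$ on isometry classes of flat Hermitian bundles on $B$ with the following properties.*

1. *$\nu(H,g_1)-\nu(H,g_0)=\int_B\widetilde{\mathrm{ch}}{}^{\rm o}(H,g_0,g_1)$.*
2. *$\int_BT(H^\bullet)=\sum_j(-1)^j\nu(H^j)$ for every exact sequence $H^\bullet$ of flat bundles.*
3. *$\nu$ vanishes on trivial bundles with parallel metrics.*

*Proof.* We use three facts from Appendix I of [BL]. The torsion of an exact sequence satisfies the anomaly formula. It vanishes on orthogonally split sequences. For a double complex with exact rows and columns, the alternating sums of the torsions of the rows and of the columns agree modulo exact forms.

Choose a metric on a representative of each irreducible flat bundle, taking a parallel one on the trivial line. Put $\nu=0$ for these metrics, and define $\nu$ for other metrics by (1). This is consistent, since automorphisms are scalars and $\widetilde{\mathrm{ch}}{}^{\rm o}(g,cg)$ has degree $0$ for constant $c$.

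By induction on the length of $H$, put
$$\nu(H)=\nu(H')+\nu(H/H')-\int_BT(H'\to H\to H/H')$$
for a proper non-zero flat subbundle $H'$. Nested subbundles give the same value, by the identity for double complexes and induction. Two subbundles $H'$ and $H''$ can be compared through their sum or their intersection, unless $H=H'\oplus H''$. In that case the anomaly formula lets us assume that the sum is orthogonal, and both values are $\nu(H')+\nu(H'')$.

Properties (1) and (3) follow by induction. Property (2) follows by cutting $H^\bullet$ into short exact sequences. ∎

We extend $\nu$ to graded bundles by alternating sums, and set
$$\begin{aligned}I_{\rm an}(M,h)&=\int_B\mathcal T+\nu(H,g^H_{L^2})+\int_B\int_{M/B}\mathrm{ch}^{\rm o}(F,g^F)\,(\nabla^{TX}h)^*\psi,\\ I_{\rm comb}(M,h)&=\int_BT+\nu(H,g_V^H),\\ I_J(M,h)&=\operatorname{rk}F\int_C{}^0\!J(T^sX-T^uX).\end{aligned}$$
Theorem 0.4 asserts that the defect
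$$\mathcal D=I_{\rm an}-I_{\rm comb}-I_J$$
vanishes. By Theorem 0.1 of [G1] and (T2), it does so if $h$ is fibre-wise Morse.

The defect does not depend on $\nu$. By naturality, a base change transversal to the birth-death set multiplies it by the degree. All three terms vanish for data pulled back from a family over a point.

**3.3. Lemma.** *The defect $\mathcal D(M,h)$ is independent of the auxiliary data and invariant under homotopies of $h$. The three terms are separately invariant under a deformation if $(F,g^F)$, restricted to the critical manifold $Z\subset M\times[0,1]$ of the deformation, is pulled back from manifolds of dimension at most $n$.*

*Proof.* After a perturbation relative to the ends, the homotopy is transversal. By [BL] and the definition of $\psi$,
$$d\mathcal T=\int_{M/B}e(TX,\nabla^{TX})\,\mathrm{ch}^{\rm o}(F,g^F)-\mathrm{ch}^{\rm o}(H,g^H_{L^2}),\qquad d\bigl((\nabla^{TX} h)^*\psi\bigr)=e(TX,\nabla^{TX})-\delta_Z .$$
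By these equations, (3.1) and Stokes' theorem, both $I_{\rm an}$ and $I_{\rm comb}$ change by $\int_Z\mathrm{ch}^{\rm o}(F,g^F)$. In the second case, the omitted pairs of sheets cancel in this integral. The term $I_J$ does not change, since $Z$ is an oriented bordism. Under the last hypothesis, the integral vanishes because $\dim Z=n+1$. ∎

In particular, the three terms do not change as long as the critical set and the metric of $F$ on it stay fixed.

### 3.c. Additivity

**3.4. Lemma.** *Let $\varphi$ be a split Morse–Bott function on $E$, and suppose that*
$$\operatorname{rk}H^*(E/B;F)=\sum_j\operatorname{rk}H^*(M_j/B;F).$$
*Then $I(E,\varphi^\natural)=\sum_j(-1)^{i_j}I(M_j,h_j)$ for $I=I_{\rm comb}$ and for $I=I_J$.*

*Proof.* For $I_J$, this holds because ${}^0\!J$ is additive and vanishes on trivial bundles.

A shift by one changes the sign of $I_{\rm comb}$, and concordances preserve it. By (T3) and induction, it suffices to prove additivity for a subcomplex $V'\subset V$ spanned by the generators above a regular level, with quotient $V''$. By the assumption on ranks, the cohomology sequence $0\to H'\to H\to H''\to0$ is exact.

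For $s\in[0,1]$, let $A'_s$ arise from $A'$ by multiplying its component $V''\to V'$ by $s$. It is flat and compatible with expansions, and $A_0'$ is the direct sum. For $s>0$, passing to $A_s'$ is equivalent to multiplying the metric of $V'$ by $s^2$. Over $B\times(0,1]$, this rescaling changes $\mathrm{ch}^{\rm o}(V,g^V)$ only in degree $1$. By (3.1), $I_{\rm comb}(A'_s)$ is constant for $s>0$.

The cohomology $H_s$ has constant rank on $[0,1]$, so $\int_BT(A_s')$ is continuous at $0$. So is
$$\nu(H_s)=\nu(H')+\nu(H'')-\int_BT(H'\to H_s\to H'').$$
Hence $I_{\rm comb}(A'_1)=I_{\rm comb}(A'_0)$, and the latter is additive. ∎

**3.5. Lemma.** *For even $N>0$, each of the three terms satisfies $I(M\times S^N,h+\theta)=2I(M,h)$.*

*Proof.* The function $h+\theta$ deforms to $\theta^\natural$ with fixed critical set. So Lemma 3.4 and the Künneth formula settle $I_{\rm comb}$ and $I_J$.

For product data, the positive-degree part of $\mathcal T$ is multiplied by $\chi(S^N)=2$, by the product formula of [BL]. The term $\nu$ doubles, since the new cohomology consists of two copies of $H$ with metrics rescaled by constants.

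Finally, $\psi$ is the transgression of the Mathai–Quillen Thom form, which is multiplicative. The transgression of the product is thus a sum of two terms. In the first, the sphere contributes a pull-back of its Thom form, with integral $2$. In the second, it contributes a form of degree $N-1$, with integral $0$. ∎

**3.6. Proposition.** *Let $B$ be stably parallelisable and $M$ connected. Then there is a family $M^\sharp\to B$ with connected fibres and a section, carrying a flat bundle and a generalised Morse function $h^\sharp$, such that*
$$\mathcal D(M^\sharp,h^\sharp)=-2\,\mathcal D(M,h).$$

*Proof.* Let $Y$ be the total space $M$, regarded as a single manifold, and fix a Morse function $h_Y$ on it. Consider the constant family $E=B\times Y\times S^2$, with $F$ pulled back from $Y$.

The graph of $p$ embeds $M$ as a subbundle of $B\times Y$, with fibre-wise normal bundle $p^*TB$. Since $TB\oplus\mathbb R$ is trivial, we obtain a fibre-wise tube $M\times\mathbb R^q\subset E$, where $q=n+2$ is even. We choose it away from the poles and so that $\theta$ depends only on the last coordinate. On the tube, $F$ is pulled back from $M$.

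Deform $\theta$ through functions $\varphi_u$, within a compact set $K\subset\mathbb R^q$, by creating a pair of critical points of indices $q-1$ and $q$. Then $\varphi=\varphi_1$ is a split Morse–Bott function on $E$. In increasing order, its critical manifolds are
$$B\times Y,\quad M,\quad M,\quad B\times Y,\qquad\text{of indices }0,\ q-1,\ q,\ 2.$$
We equip them with $h_Y$ and $h$, and we assume that the level $0$ separates the two copies of $M$.

Put $U_\pm=\{\pm\varphi\ge0\}$. On the doubles $DU_\pm$, take $\varphi^\natural$ on one half and $(-\varphi)^\natural$ on the other. We let $(M^\sharp,h^\sharp)$ be $DU_-$ with this function. The fibres of $U_-$ arise from $Y\times D^2$ by attaching handles of positive index, so the fibres of $M^\sharp$ are connected. A point of $Y$ gives a section.

*The terms $I_{\rm comb}$ and $I_J$.* The critical manifolds in $M^\sharp$ are $B\times Y$, $M$, $M$, $B\times Y$, of indices $0$, $q-1$, $1$, $2$. Let $U$ be a fibre of $U_-$, and let $X$ be the corresponding fibre of $p$. The projection to $Y$ retracts $U$ onto the minimum set, so
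$$\dim H^*(U;F)=\dim H^*(Y;F)+\dim H^*(X;F).$$
The same holds with coefficients in $F^*\otimes o(TY)$. By Poincaré duality on $U$, $Y$ and $X$, it follows that $H^*(U,\partial U;F)$ has the same dimension as $H^*(U;F)$.

The double $DU$ retracts onto $U$, so its cohomology is the sum of these two spaces. Lemma 3.4 therefore applies. It gives $I(M^\sharp,h^\sharp)=-2I(M,h)$ for $I=I_{\rm comb}$ and $I=I_J$.

*The term $I_{\rm an}$.* The gluing formula of [PZZ1] reads as follows. Let a family be cut along a fibre-wise hypersurface, with all data of product form on a collar $U_3$. Let $U_1$ and $U_2$ be the two pieces, each enlarged by $U_3$. With absolute boundary conditions, the form
$$\mathcal T-\mathcal T(U_1)-\mathcal T(U_2)+\mathcal T(U_3)+T(\mathcal H)$$
is exact, where $\mathcal H$ is the Mayer–Vietoris sequence with its $L^2$-metrics. This holds for all flat bundles. By Lemma 3.2, it says that $\int_B\mathcal T+\nu(H,g^H_{L^2})$ satisfies inclusion-exclusion.

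Choose data of product form near $\varphi^{-1}(0)$, and apply this formula to $E$, $DU_-$ and $DU_+$. We obtain
$$I_{\rm an}(DU_-)+I_{\rm an}(DU_+)=I_{\rm an}(E,\varphi^\natural)+I_{\rm an}(E,(-\varphi)^\natural),\tag{3.7}$$
because the terms involving $\psi$ on the two sides are integrals over the same four pieces.

We claim that both terms on the right vanish. Without changing the critical set or the metric on it, deform $e$ and $g^F$ so that on a neighbourhood of $M\times K$ they are the pull-backs of $h$ and $g^F$ from $M$. The critical manifold of the homotopy $\pm\varphi_u+\epsilon e$ then consists of $C\times(\text{an arc})$ and of constant points over the poles. By Lemma 3.3, this homotopy preserves $I_{\rm an}$.

At $u=0$, only the constant critical points remain. Keeping them fixed, we deform all data to data pulled back from $Y\times S^2$. This proves the claim.

The two critical manifolds of $\varphi$ in $U_+$ are local maxima. The gradient flow thus gives
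$$U_+\cong M\times D^q\ \sqcup\ B\times Y\times D^2,\qquad DU_+\cong M\times S^q\ \sqcup\ B\times Y\times S^2 .$$
With fixed critical set, the function on $DU_+$ deforms to $h+\theta$ on the first part and to $h_Y+\theta$ on the second. So $I_{\rm an}(DU_+)=2I_{\rm an}(M,h)$ by Lemma 3.5. Now (3.7) gives $I_{\rm an}(M^\sharp,h^\sharp)=-2I_{\rm an}(M,h)$. ∎

### 3.d. Conclusion

*Proof of Theorem 0.4.* Suppose first that $p$ has connected fibres and a section. Choose an even $N\ge n$, and choose $\kappa$ as in Theorem 0.3. By Lemmas 3.5 and 3.3 and the Morse case,
$$2\deg\kappa\cdot\mathcal D(M,h)=\mathcal D(\kappa^*M\times S^N,\kappa^*h+\theta)=0.$$

In general, framed bordism maps onto rational homology by Serre's theorem. After a base change of non-zero degree, we may therefore assume that $B$ is stably parallelisable. Since $\mathcal D$ is additive over components, we may also assume that $M$ is connected. Proposition 3.6 and the first case give $\mathcal D(M,h)=0$. ∎

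*Proof of Corollary 0.5.* All three classes are natural and lie in positive even degrees. By Thom's theorem, it suffices to integrate over a closed oriented base of positive even dimension.

Let $g^F$ and $g^H$ be parallel, and let $h$ be a framed function. One may first multiply $M$ by $\mathbb RP^{2N}$, as in [G1]; this changes none of the classes. By the definitions in [G1] and [G2], the classes $\mathcal T(M/B;F)$ and $\tau(M/B;F)^{[\geq2]}$ are represented by the positive-degree parts of
$$\mathcal T+\widetilde{\mathrm{ch}}{}^{\rm o}(H,g^H,g^H_{L^2})\qquad\text{and}\qquad T(A',g^V,h^V)+\widetilde{\mathrm{ch}}{}^{\rm o}(H,g^H,g^H_V).$$
Their difference integrates to the left-hand side of Theorem 0.4.

On the right-hand side, $\mathrm{ch}^{\rm o}(F,g^F)=0$. The framing trivialises $T^uX$, so ${}^0\!J(T^sX-T^uX)={}^0\!J(TX)|_C$. Finally, $C$ is the zero set of a transversal section of $TX$, and hence Poincaré dual to $e(TX)$. ∎
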